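\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\Large\bf Failure of weighted decay and of absolute continuity\\[2mm]
for Schr\"odinger equation with slowly decaying\\[2mm]
magnetic and scalar potentials}
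\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
In every dimension $d\ge2$ we construct smooth potentials of size $|x|^{-2/3+0}$, with
derivatives of size $|x|^{-1+0}$, for which the Schr\"odinger operator has purely singular
continuous spectrum. The potential can be purely magnetic, or scalar and nonnegative. It belongs to
$L^p(\langle x\rangle^{1-d}dx)$ for every $p>1$. This disproves Simon's multidimensional $L^2$
conjecture, as well as its version for potentials $\cO(|x|^{-1/2-\ve})$, and shows that the decay
of the force required in long-range spectral theory is sharp. No nonzero solution has square
integrable weighted decay. For the proof we build an almost perfect mirror out of
weak curved waveguides.
\smallskip

\noindent{\em Keywords}: weighted decay, magnetic Schr\"odinger equation, slowly decaying
potentials, absolutely continuous spectrum, $L^2$ conjecture.
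\smallskip

\noindent{\em Mathematics Subject Classification}: 35J10, 35P25, 47A40, 81Q10
\end{abstract}

\section{Introduction}

We show that slowly decaying potentials can destroy the weighted decay, and the absolutely
continuous spectrum itself, for the equation
\begin{equation}\label{SE}
 i\dot\psi(x,t)=H\psi(x,t):=[-i\nabla-A(x)]^2\psi(x,t)+V(x)\psi(x,t),\qquad x\in\R^d,\quad d\ge2 .
\end{equation}
Write $\langle x\rangle=(1+|x|^2)^{1/2}$, and let $L^2_\sigma$ be the space with the norm
$\|\langle x\rangle^\sigma\psi\|_{L^2}$. Let $\cX$ consist of the real functions
$W\in C^\infty(\R^d)$ such that, for every $\delta>0$ and every multi-index $\alpha$,
\begin{gather}
 |\pa^\alpha W(x)|\le C_{\alpha,\delta}\langle x\rangle^{-(2+|\alpha|)/3+\delta},\label{X1}\\
 \int|W(x)|^{1+\delta}\langle x\rangle^{1-d}\,dx<\infty .\label{X2}
\end{gather}
This is a Fr\'echet space with the norms
\[
 \|W\|_{(n)}=\sum_{|\alpha|\le n}\sup_x\,\langle x\rangle^{(2+|\alpha|)/3-1/n}|\pa^\alpha W(x)|
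 +\|W\|_{L^{1+1/n}(\langle x\rangle^{1-d}dx)},\qquad n=1,2,\dots
\]
Two cases will be treated in parallel:
\[
 \text{{\it scalar}: }\ A=0,\ \ V\in\cX,\ \ V\ge0;\qquad\qquad
 \text{{\it magnetic}: }\ V=0,\ \ A\in\cX^d .
\]
In each case the potentials form a complete metric space $\cP$, in which the compactly supported
potentials are dense. The main result is as follows.

\begin{theorem}\label{main}
Let $d\ge2$. In both cases there is a dense $G_\delta$ set of potentials in $\cP$ for which the
spectrum of $H$ is $[0,\infty)$ and is purely singular continuous. For these potentials every
solution to \eqref{SE} with $0\ne\psi(0)\in L^2$ satisfies
\begin{equation}\label{nodecay}
 \int_\R\|\psi(t)\|^2_{L^2_{-\sigma}}\,dt=\infty\qquad\text{for all }\sigma\ge0 .
\end{equation}
\end{theorem}

We now describe the earlier work. For short-range potentials, Agmon \cite{A} proved the limiting
absorption principle and the absence of singular continuous spectrum. For faster decaying
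potentials in $\R^3$, the weighted decay $\cO(|t|^{-3/2})$ in the continuous spectral subspace
is due to Jensen and Kato \cite{JK} in the scalar case, and to Komech and Kopylova \cite{KK} in
the magnetic case. See \cite{EGS} for Strichartz estimates and \cite{BK} for the
$L^1\to L^\infty$ estimate.

The basic question about this theory is how slowly the potentials may decay before the
absolutely continuous spectrum disappears. In one dimension the answer is known. This spectrum
survives if $V=\cO(|x|^{-1/2-\ve})$, by Christ and Kiselev \cite{CK} and Remling \cite{Re}, and more
generally if $V\in L^2$, by Deift and Killip \cite{DK}. The exponent $1/2$ is sharp
\cite{Pe,KU}. Simon \cite[Problem 8]{S00} conjectured that for $d\ge2$ the condition
\begin{equation}\label{Simon}
 \int|V(x)|^2|x|^{1-d}\,dx<\infty
\end{equation}
implies that $-\Delta+V$ has absolutely continuous spectrum of infinite multiplicity on
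$[0,\infty)$. Positive results were obtained for random potentials \cite{B}, for oscillating
potentials \cite{D1}, and for potentials with small angular derivatives \cite{Pr}; see the survey
\cite{D2}. To our knowledge the conjecture has been open even for $V=\cO(|x|^{-1/2-\ve})$.

Theorem \ref{main} disproves both versions in every dimension $d\ge2$, since \eqref{X1} implies
\eqref{Simon}. Its hypotheses are sharp in two respects.
\smallskip

\noindent i) By \eqref{X1}, the electric field $\nabla V$ and the magnetic field $dA$ are
$\cO(|x|^{-1+\delta})$ for every $\delta>0$. If the potentials decay and these fields are
$\cO(|x|^{-1-\delta})$ for some $\delta>0$, then the positive spectrum is purely absolutely
continuous, by Ikebe and Sait\=o \cite{IS}. Hence $1/3$ cannot be replaced by a larger number in
\eqref{X1}.
\smallskip

\noindent ii) For $d\ge3$ and $V\ge0$, the absolutely continuous spectrum survives if \eqref{X2}
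holds with $\delta=0$, by Laptev, Naboko and Safronov \cite{LNS}. Thus the critical exponent in
\eqref{Simon} is $1$ rather than $2$.
\smallskip

\noindent
For $d=2$, Miller and Simon \cite{MS} found magnetic fields $\cO(|x|^{-1+\delta})$ with pure point
spectrum, but their vector potentials grow at infinity. We do not decide whether a bound
$|V|\le C\langle x\rangle^{-\gamma}$ with $2/3\le\gamma\le1$, without conditions on the derivatives,
preserves the absolutely continuous spectrum.

It remains to explain the method. A channel of width $w$ and depth $w^{-2}$ carries a wave of
unit frequency around any bend of radius much larger than $w^3$. At distance $|x|$ from the origin
we can therefore make a U-turn with $w=|x|^{1/3-0}$. We first use a weak angular lattice to split
an outgoing spherical wave adiabatically into narrow beams. Each beam enters its own channel,
turns around, and comes back from the opposite direction. The channels are congruent, so the
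beams return with a common phase and recombine into an incoming spherical wave. This mirror
works at all positive energies and is arbitrarily small in $\cP$ (Theorem \ref{mirror}). It forces
the spectral measures to concentrate on sets of small Lebesgue measure.

The Baire argument follows Simon \cite{S95}, and the use of distant reflectors goes back to
Pearson \cite{Pe}. Waves bound in widening straight channels appear in the work of Yafaev \cite{Y1}.
We also use the adiabatic approximation \cite{Ka}, Gaussian beams \cite{Ra}, and a simple
operator integral in the spirit of \cite{BS}.

\section{Compactly supported potentials}\label{s2}

For every potential in $\cP$ the operator $H$ is selfadjoint on the Sobolev space of order two, and
its spectrum is $[0,\infty)$. Zero is not an eigenvalue, since $H\psi=0$ gives $\nabla|\psi|=0$ by the
diamagnetic inequality. Convergence of potentials in the norm $\|\cdot\|_{(2)}$ implies strong
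resolvent convergence.

Put $m=d-1$ and $x=r\theta$, where $r=|x|$ and $\theta$ lies on the unit sphere $\Sp$. Let $H_*$ be
the operator with a compactly supported potential from $\cP$. The following facts are classical
(see \cite{A}, \cite[Ch.~XIV]{Ho}, \cite{Y2}).
\smallskip

\noindent i) The spectrum of $H_*$ is purely absolutely continuous. For $k>0$ and compactly supported
$f\in L^2$, the functions $(H_*-k^2\mp i0)^{-1}f$ are the unique outgoing and incoming solutions to
$(H_*-k^2)u=f$. They have the asymptotics
\[
 r^{-m/2}e^{\pm ikr}\big[(\cF_\pm f)(k,\pm\theta)+\cO(r^{-1})\big],\qquad r\to\infty .
\]
On functions supported in a fixed ball, $f\mapsto(\cF_\pm f)(k,\cdot)$ is bounded from $L^2$ to
$L^2(\Sp)$, locally uniformly in $k$.
\smallskip

\noindent ii) The maps $\cF_\pm$ extend to unitary operators from $L^2(\R^d)$ onto
$L^2(\R_+\times\Sp,\frac2\pi k^2dk\,d\theta)$ which transform $H_*$ into multiplication by $k^2$.
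\smallskip

\noindent iii) The operator $\cF_+\cF_-^{-1}$ acts as a norm continuous family of unitary operators
$S(k)$ in $L^2(\Sp)$. Each $S(k)$ is a scalar plus a compact operator, so its spectrum is countable.
\smallskip

Let $Y$ be a real spherical harmonic and let $\vp\in C_0^\infty(\R_+)$. The Hankel function gives
an outgoing solution to $(-\Delta-k^2)u^+=0$ in $\R^d\setminus0$,
\begin{equation}\label{hankel}
 u^+(k,x)=r^{-m/2}e^{ikr}Y(\theta)(1+c(kr)),\qquad c^{(j)}(t)=\cO(t^{-1-j}),\quad t\to\infty .
\end{equation}
Put $(\cT u)(x)=\overline{u(-x)}$ and $u^-=\cT u^+$. Take a smooth radial function $\chi_0$ which equals
$1$ for large $r$ and vanishes on a ball containing the support of the potential. The sources
\[
 F^\pm(k)=\vp(k)(H_*-k^2)(\chi_0u^\pm)=\vp(k)[-\Delta,\chi_0]u^\pm
\]
are supported in a fixed ball. By i),
\begin{equation}\label{Fpm}
 \big(\cF_\pm F^\pm(k)\big)(k,\theta)=\vp(k)Y(\theta).
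\end{equation}

\section{Perturbed equation}

\subsection{Substitution of $\sqrt H$ for the spectral parameter}

For a selfadjoint operator $H\ge0$ and $F\in C_0^1(\R_+;L^2)$, define
\begin{equation}\label{D}
 \cD_HF=\int_0^\infty 1_{[k,\infty)}(\sqrt H)\,\pa_kF(k)\,dk .
\end{equation}
The next lemma converts approximate solutions of the stationary equation into spectral
information. It requires no resolvent estimates for $H$.

\begin{lemma}\label{lD}
i) $\cD_H(gF)=g(\sqrt H)\cD_HF$ for every bounded scalar function $g\in C^1(\R_+)$.\\
ii) $\cD_H[(H-k^2)\Psi]=0$ for every $\Psi\in C_0^1(\R_+;D(H))$.\\
iii) For any $l>0$ and any real $\Phi\in C^1(\R_+)$,
\begin{equation}\label{trace}
 \|\cD_HF\|_{L^2}\le l^{1/2}\|F\|_{L^2(dk\,dx)}+l^{-1/2}\|\pa_k(e^{-i\Phi}F)\|_{L^2(dk\,dx)} .
\end{equation}
iv) If $H_R\to H_*$ in the strong resolvent sense, then $\cD_{H_R}F^\pm\to\cF_\pm^{-1}(\vp Y)$ in $L^2$.
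\end{lemma}

\begin{proof}
Realize $\sqrt H$ as multiplication by a function $\lambda(\xi)$ in a space $L^2(d\xi)$. Then $F$ is
represented by a function $\hat F(k,\xi)$ which is absolutely continuous in $k$ for almost all $\xi$,
and $\cD_HF$ is represented by $\hat F(\lambda(\xi),\xi)$. This gives i) and ii). Next,
\[
 |\hat F(\lambda(\xi),\xi)|^2\le2\int|\hat F|\,|\pa_k(e^{-i\Phi}\hat F)|\,dk
 \le\int\big(l|\hat F|^2+l^{-1}|\pa_k(e^{-i\Phi}\hat F)|^2\big)\,dk,
\]
and integration in $\xi$ gives iii). Finally, $H_*$ has no eigenvalues, so the spectral projections in
\eqref{D} converge strongly for every $k$. Hence $\cD_{H_R}F^\pm\to\cD_{H_*}F^\pm$. In the
representation $\cF_\pm$ the limit equals $(\cF_\pm F^\pm(k))(k,\theta)$, and \eqref{Fpm} gives iv).
\end{proof}

\subsection{Distant mirrors}

The following theorem is the core of the paper. It is proved in Appendix A.

\begin{theorem}\label{mirror}
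Let $n\ge2$. In both cases there exist, for large $R$, compactly supported potentials $W_R\in\cP$ which
vanish for $|x|\le R$, real functions $\Theta_R\in C^\infty(\R_+)$, and numbers $L_R\to\infty$, with the
following properties as $R\to\infty$.\\
i) $\|W_R\|_{(j)}\to0$ for $1\le j\le n$.\\
ii) $\Theta_R(k)/L_R\to k$ in $C^2$ on compact subsets of $\R_+$.\\
iii) Let $H_R$ be obtained by adding $W_R$ to the potential of $H_*$. Then, for all $H_*$, $\vp$ and $Y$
as in Section \ref{s2},
\begin{equation}\label{echo}
 \cD_{H_R}F^++e^{i\Theta_R(\sqrt{H_R})}\,\cD_{H_R}F^-\to0\quad\text{in }L^2 .
\end{equation}
\end{theorem}

\begin{cor}\label{cU}
The unitary operators $\cU_R=e^{i\Theta_R(\sqrt{H_R})}$ converge strongly to $\cU=-\cF_+^{-1}\cF_-$.
\end{cor}

\begin{proof}
By Theorem \ref{mirror} i), $H_R\to H_*$ in the strong resolvent sense. So \eqref{echo} and Lemma
\ref{lD} iv) give $\cU_R\cF_-^{-1}(\vp Y)\to-\cF_+^{-1}(\vp Y)$. The functions $\cF_-^{-1}(\vp Y)$ span a
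dense subspace of $L^2$.
\end{proof}

\subsection{Singular spectrum}

Fix $f\in L^2$ and a nonnegative $\omega\in C_0^\infty(\R_+)$. Let $\fm$ be the spectral measure of
$\sqrt H$ for the vector $f$, and put
\[
 N(H)=\inf_G\Big[\int\omega G\,dk+\int\omega(1-G)\,d\fm\Big],
\]
where $G$ runs over the continuous functions from $\R_+$ to $[0,1]$. For each $G$ the bracket is
continuous on $\cP$, so $N$ is upper semicontinuous. If $\fm'$ is the density of the absolutely
continuous part of $\fm$, then
\begin{equation}\label{Nlow}
 N(H)\ge\int\omega\min(1,\fm')\,dk .
\end{equation}

\begin{lemma}\label{lN}
For the operators of Theorem \ref{mirror}, $N(H_R)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
{\it Step i)} Let $\mathbb T$ be the unit circle with normalized measure $dz$, and let $K(k,z)$ be a
continuous function with compact support in $\R_+\times\mathbb T$. We claim that
\begin{gather}
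 K(\sqrt{H_R},\cU_R)\to K(\sqrt{H_*},\cU)\quad\text{strongly},\label{lim1}\\
 \int K(k,e^{i\Theta_R(k)})\,dk\to\iint K(k,z)\,dk\,dz .\label{lim2}
\end{gather}
By uniform approximation it suffices to take $K=g(k)z^j$ with $g\in C_0^\infty(\R_+)$ and $j\in\mathbb Z$.
The limit $\cU$ is unitary, so Corollary \ref{cU} gives $\cU_R^j\to\cU^j$ strongly for all $j$. This
proves \eqref{lim1}. For $j\ne0$, integration by parts and Theorem \ref{mirror} ii) show that the left
side of \eqref{lim2} is $\cO(1/L_R)$. For $j=0$ the two sides coincide.
\smallskip

\noindent{\it Step ii)} In the representation $\cF_-$ the operator $\cU$ acts as $-S(k)^{-1}$. Hence the
joint spectral measure of $(\sqrt{H_*},\cU)$ is carried by the set
\[
 \Sigma=\{(k,z)\in\R_+\times\mathbb T:\ z\text{ belongs to the spectrum of }-S(k)^{-1}\}.
\]
This set is closed in $\R_+\times\mathbb T$ and has countable sections, so its measure $dk\,dz$ is zero.
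Given $\delta>0$, choose a continuous function $G(k,z)$ with values in $[0,1]$ such that $G=1$ on
$\Sigma$ and $\iint\omega G\,dk\,dz<\delta$. Use $G(k,e^{i\Theta_R(k)})$ in the definition of $N(H_R)$.
The second integral tends to zero by \eqref{lim1} with $K=\omega(1-G)$. The first one is eventually
less than $\delta$ by \eqref{lim2}.
\end{proof}

\begin{theorem}\label{sc}
For a dense $G_\delta$ set of potentials in $\cP$, the spectrum of $H$ is purely singular continuous.
\end{theorem}

\begin{proof}
For each $\delta>0$ the set $\{N<\delta\}$ is open in $\cP$. It is also dense. Indeed, any nonempty open
set contains a compactly supported potential, together with a neighborhood defined by finitely many
norms $\|\cdot\|_{(j)}$, and we can apply Theorem \ref{mirror} i) and Lemma \ref{lN}.

Let $f$ run over an orthonormal basis, let $\omega$ run over a sequence such that the sets $\{\omega>0\}$
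cover $\R_+$, and let $\delta=1,1/2,1/3,\dots$ By the Baire theorem, all the corresponding functions $N$
vanish on a dense $G_\delta$ set. On this set $H$ has no absolutely continuous spectrum, by \eqref{Nlow}.

The potentials for which $H$ has no eigenvalues form a $G_\delta$ set. By \cite[Theorem 1.1]{S95}, this
holds in any complete metric space of selfadjoint operators in which convergence implies strong
resolvent convergence. This set is dense, since it contains the compactly supported potentials.
It remains to intersect the two sets.
\end{proof}

\section{Absence of time decay}

We complete the proof of Theorem \ref{main}. Let $H$ be as in Theorem \ref{sc}, and suppose that the
integral \eqref{nodecay} is finite for some $\sigma$. For $f\in C_0^\infty(\R^d)$ the function
$(\psi(t),f)$ then belongs to $L^2(\R)$. It is the Fourier transform of the spectral measure of $H$
for the pair $\psi(0),f$. This measure is therefore absolutely continuous. It is also singular, so it
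vanishes. Hence $(\psi(0),f)=0$ for all such $f$, and $\psi(0)=0$. \qed
\medskip

In particular, no nonzero solution decays in a weighted norm like $|t|^{-1/2-\ve}$ as $t\to\pm\infty$.
The limiting absorption principle fails on every interval in $(0,\infty)$, since it would imply that
the spectrum in this interval is absolutely continuous.

\appendix
\section{Proof of Theorem \ref{mirror}}

We construct the potential $W_R$ together with a compactly supported approximate solution of the
stationary equation with the source $F^++e^{i\Theta_R}F^-$. Put
\[
 \eta=\frac1{4n(n+2)}\le\frac1{32},\qquad a=\frac12-\eta,\qquad b=\frac13-\eta,\qquad \ell=R^{a+\ve}.
\]
The number $\ve>0$ is fixed, and is sufficiently small in terms of $n$ and $d$. Let $\mu=1$ in the
scalar case and $\mu=k$ in the magnetic case. Fix a smooth function $\zeta:\R\to[0,1]$ with $\zeta(t)=0$
for $t\le0$ and $\zeta(t)=1$ for $t\ge1$.

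All estimates are uniform in $k\in\supp\vp$, and $o(1)$ refers to $R\to\infty$. The notation
$f=\cO^*(Z)$ means that
\[
 |f|+|\pa_kf|\le C|x|^{C_0\ve}Z .
\]
Here $C_0$ denotes constants depending only on $d$, while $C$ may depend on $n,\ve,\vp,Y$ but not on $R$.

We will use \eqref{trace} in the following form. Let $t$ be either the radius $r$ or the coordinate
along a tube. Denote by $\|\cdot\|_\perp$ the $L^2$ norm over a cross section $t={\rm const}$.

\begin{lemma}\label{rule}
Let $F=e^{i\Phi(k,t)}f(k,x)$, where $\Phi$ is real and $|\pa_t\pa_k\Phi|\le C$. Suppose that on the
support of $f$ the coordinate $t$ ranges over an interval of length $l\ge1$, and that
$\|f\|_\perp\le\delta/l$ and $\|\pa_kf\|_\perp\le\delta$. Then $\|\cD_H(\vp F)\|_{L^2}\le C\delta$ for any
$H\ge0$.
\end{lemma}

\begin{proof}
Let $t_0$ be a point of the interval. Then $\|\vp F\|\le C\delta l^{-1/2}$ and
$\|\pa_k(e^{-i\Phi(k,t_0)}\vp F)\|\le C\delta l^{1/2}$ in $L^2(dk\,dx)$. Apply \eqref{trace}.
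\end{proof}

\subsection{The lattice}

Divide each face of the cube $[-1,1]^d$ into equal cubes with side of order $R^{-1/4}$, and project them
radially to $\Sp$. We call the images {\it blocks}. Choose even functions
$\chi,\tilde\chi\in C^\infty(\Sp)$ with values in $[0,1]$ and with derivatives of order $j$ bounded by
$C_jR^{(1/4+\ve)j}$. We require that $\tilde\chi=1$ on $\supp\chi$, that $\tilde\chi=0$ within distance
$R^{-1/4-\ve}$ of the boundaries of the blocks, and that $\chi=1$ beyond distance $5R^{-1/4-\ve}$ from
them. The set $\{\chi\ne1\}$ has measure $\cO(R^{-\ve})$.

In each block let $p\in\R^m$ be Cartesian coordinates of the orthogonal projection of $\theta$ to the
tangent plane at the center of the block. For opposite blocks choose them so that $p(-\theta)=p(\theta)$.
Then
\begin{equation}\label{sphere}
 |p|\le CR^{-1/4},\qquad
 \Delta_\Sp=\Delta_p-\sum p_ip_j\pa_{p_i}\pa_{p_j}-m\,p\cdot\nabla_p .
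\end{equation}
In the scalar case put $z=Rp/\ell$ and $U(z)=m-\sum\cos z_i$. In the magnetic case put
$U(z)=-\sum\cos z_i$, and let $z=Rp/\ell$ in one block of each opposite pair and
$z=Rp/\ell+(\pi,\dots,\pi)$ in the other. As a function of $\theta$, $U$ is even in the scalar case and
odd in the magnetic case. Define
\begin{equation}\label{width}
 w_0(\rho)=R^a+\rho^b,\qquad \Lambda=2\Big(\frac{2\ell}{w_0(2R)}\Big)^4\sim32R^{4\ve},\qquad
 \ell_r=\frac{\ell r}R ,
\end{equation}
and, for $R\le r\le3R$,
\[
 \lambda(r)=\Lambda\,\zeta\Big(\frac{2r}R-\frac52\Big),\qquad
 q(x)=\lambda(r)\,\ell_r^{-2}\,\tilde\chi(\theta)\,U(z).
\]
The lattice potential $W_{\rm lat}$ is $V=q$ in the scalar case and $A=-\frac12q\,\theta$ in the magnetic
case. It is even in both cases, so the corresponding operator $H_{\rm lat}$ commutes with $\cT$.

For $\tau\ge0$ consider $M_\tau=-\Delta_z+\tau U$ on the torus $(\R/2\pi\mathbb Z)^m$. Let $e_\tau$ be its
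lowest eigenvalue, which is simple, and let $\phi_\tau>0$ be the eigenfunction with mean square $1$. Thus
$e_0=0$ and $\phi_0=1$. Denote the normalized Gaussian in $\R^m$ by
\[
 g_w(y)=(\pi w^2)^{-m/4}e^{-|y|^2/2w^2}.
\]
The function $U$ has a single minimum on the torus, with Hessian equal to the identity. By the harmonic
approximation \cite{S83}, the gap above $e_\tau$ tends to infinity as $\tau\to\infty$, and
\begin{equation}\label{harm}
 \big\|\phi_\tau-(2\pi)^{m/2}g_{(2/\tau)^{1/4}}\big\|_{L^2([-\pi,\pi]^m)}\to0 .
\end{equation}
By continuity the gap is bounded below for all $\tau\ge0$. Since $\pa_\tau\phi_\tau\perp\phi_\tau$, we can
define $\phi^1_\tau=(M_\tau-e_\tau)^{-1}\pa_\tau\phi_\tau$, orthogonal to $\phi_\tau$. Perturbation theory
bounds all $\tau$-derivatives of $\phi_\tau$ and $\phi^1_\tau$ in $L^2$, and those of $\pa_\tau e_\tau$,
uniformly in $\tau$. By elliptic regularity, each derivative of $\phi_\tau$ or $\phi_\tau^1$ in $(\tau,z)$
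is bounded pointwise by a power of $1+\tau$.

Now let $\tau=\tau(r)=\mu\lambda(r)$, so that $\tau\le CR^{4\ve}$, and set
\begin{gather*}
 \Phi_0(k,r)=kr-\frac1{2k}\int_R^r\ell_s^{-2}e_{\tau(s)}\,ds,\\
 \psi^+=r^{-m/2}e^{i\Phi_0}\,\chi(\theta)Y(\theta)\big[\phi_\tau(z)+2ik\ell_r^2\,\tau'(r)\,\phi^1_\tau(z)\big].
\end{gather*}

\begin{lemma}\label{lat}
For $R\le r\le3R$ we have $(H_{\rm lat}-k^2)\psi^+=r^{-m/2}e^{i\Phi_0}\,\cO^*(R^{-1-2\eta})$.
\end{lemma}

\begin{proof}
Write $\psi^+=r^{-m/2}e^{ikr}v$. Then $(H_{\rm lat}-k^2)\psi^+$ equals $r^{-m/2}e^{ikr}$ times
\begin{equation}\label{radial}
 \big[-2ik\pa_r-r^{-2}\Delta_\Sp+\mu q\big]v+\Big[-\pa_r^2+\frac{m(m-2)}{4r^2}+\cM\Big]v ,
\end{equation}
where $\cM=0$ in the scalar case and $\cM=-iq\pa_r-\frac i2(\pa_rq)+\frac14q^2$ in the magnetic case.
The bounds below are stated after removal of the factor $e^{i(\Phi_0-kr)}$ from $v$.

We have $q=\cO^*(R^{-2a})$ and $\pa_r\Phi_0-k=\cO^*(R^{-2a})$. Each further $r$-derivative of these
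functions, or of the amplitude, gains $R^{-1}$. So the second term in \eqref{radial} is $\cO^*(R^{-4a})$.

In the first term replace $r^{-2}\Delta_\Sp$ by $\ell_r^{-2}\Delta_z$, and move the factor $\chi Y$ outside.
By \eqref{sphere} and the bounds for $\chi$, the errors are $\cO^*(R^{-1/2-2a})$ and $\cO^*(R^{-3/4-a})$.
What remains is
\[
 \chi Y\big[-2ik\pa_r+\ell_r^{-2}(M_\tau-e_\tau)\big]\big[\phi_\tau+2ik\ell_r^2\tau'\phi_\tau^1\big]
 =4k^2\chi Y\,\pa_r(\ell_r^2\tau'\phi^1_\tau)=\cO^*(R^{2a-2}).
\]
Finally, $2-2a=1+2\eta$, and the exponents $4a$, $\frac12+2a$ and $\frac34+a$ are larger.
\end{proof}

\subsection{The waveguides}

Let $\theta_1,\dots,\theta_N$ be the points of $\Sp$ at which $z\in2\pi\mathbb Z^m$ and $\chi\ne0$. Then
$N\le C(R/\ell)^m$. Distinct points among the $\pm\theta_j$ are at distance at least $\pi\ell/R$ from each
other. In the scalar case the set $\{\theta_j\}$ is symmetric about the origin. In the magnetic case it
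contains no opposite points.

Choose $\beta\in C^\infty[0,2)$ with $\beta(r)=\pi/2$ for $r\le1$, $\beta'<0$ on $(1,2)$, and
$\beta(r)=\sqrt{2-r}$ near $r=2$. The points of a plane with polar radius $r\le2$ and polar angle
$\pm\beta(r)$ form a smooth simple closed curve. It has an axis of symmetry, and it meets the unit
disc in a diameter. For each $j$ take a congruent copy $\Gamma_j^0$ in $\R^d$ for which this diameter is
$[-\theta_j,\theta_j]$. In the scalar case take the same copy for $\theta_j$ and $-\theta_j$.

\begin{lemma}\label{cross}
Two distinct curves $\Gamma^0_i$, $\Gamma^0_j$ have distinct tangent lines at every common point
other than the origin.
\end{lemma}

\begin{proof}
Distinct curves have distinct diameters, so they do not meet for $0<r\le1$. For $r>1$ the tangents are
not radial. If the planes of the curves differ, a common tangent would be the line of intersection of
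the planes, which is radial. If the planes coincide, the curves differ by a rotation through an angle
not in $\pi\mathbb Z$. A common point then has $1<r<2$ and lies on branches with opposite signs.
There the derivatives of the polar angle are $\beta'(r)$ and $-\beta'(r)$, which differ.
\end{proof}

Let $T\ge R^2$, and let $L$ be the length of $\Gamma_j=T\Gamma_j^0$. Parametrize $\Gamma_j$ by arc length
$s\in[0,L]$, starting from the origin in the direction $\theta_j$. Thus $\Gamma_j(s)=s\theta_j$ and
$\Gamma_j(L-s)=-s\theta_j$ for $s\le T$. The function $\rho(s)=|\Gamma_j(s)|$ and the curvature $\kappa(s)$
do not depend on $j$, with a suitable choice of the normals. Both are invariant under $s\mapsto L-s$.
Moreover, $\kappa=0$ for $\rho\le T$, and $|\pa_s^i\kappa|\le C_iT^{-1-i}$.

For $\rho\ge R$ the function $w_0=w_0(\rho(s))$ from \eqref{width} satisfies
\begin{equation}\label{wb}
 \rho^b\le w_0\le2\rho^a,\qquad |\pa_s^iw_0|\le C_iw_0\rho^{-i},\qquad
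 w_0\le C\rho^b\ \text{ if }\rho\ge T/4 .
\end{equation}
Consider the tube of radius $\varrho=\frac12w_0\rho^\ve$ around the part of $\Gamma_j$ where $\rho\ge R$.
In it we use the coordinates $(s,y)$, $y\in\R^m$, where $y_1$ is measured along the normal in the plane of
the curve and the other $y_i$ are orthogonal to this plane. The metric is $h^2ds^2+dy^2$ with
$h=1-\kappa y_1$.

Since $\varrho\le\ell\rho/R$, the tubes around distinct rays $\R_+(\pm\theta_j)$ are disjoint in the ball
$|x|\le T/2$. Outside this ball we use Lemma \ref{cross}. It shows that the $j$-th tube meets the tubes of
other curves only for $s$ in at most $C_R$ intervals of length $C_RT^{b+\ve}$, where $C_R$ does not depend
on $T$. We now fix $T=T(R)\ge R^2$ so large that $N+C_R\le T^\ve$, and put $L_R=L$.

In the $j$-th tube define
\[
 q_j=w_0^{-4}|y|^2\,\zeta(2-2|y|/\varrho).
\]
The potential $W_j$ is $V=q_j$ in the scalar case and $A=-\frac12q_j\Gamma_j'(s)$ in the magnetic case.
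Let $H_j$ be the corresponding operator. Put
\[
 w=\mu^{-1/4}w_0,\qquad \xi=(-k^2\kappa w^4,0,\dots,0),\qquad
 \gamma=\xi'\cdot(y-\xi)+\frac{w'}{2w}|y-\xi|^2,
\]
where primes denote derivatives in $s$. Define the phase $\Phi(k,s)$ by
\[
 \pa_s\Phi=k+\frac{w^{-4}|\xi|^2-mw^{-2}}{2k},\qquad \Phi(k,2R)=\Phi_0(k,2R).
\]
It does not depend on $j$. The guided wave is
\[
 \psi_j=\zeta(2-4|y|/\varrho)\,g_w(y-\xi)\,e^{i\Phi+ik\gamma}.
\]

\begin{lemma}\label{guide}
In the $j$-th tube, $(H_j-k^2)\psi_j=w^{-m/2}e^{i\Phi}\,\cO^*(\rho^{-1-2\eta})$.
\end{lemma}

\begin{proof}
{\it Step i)} Since $b<1/3$, \eqref{wb} gives $|\kappa|w^3\le C$. More generally,
\begin{equation}\label{xi}
 |\pa_s^i\xi|\le C_iw\rho^{-i}.
\end{equation}
Hence $|y-\xi|\ge c\,w\rho^\ve$ for $|y|\ge\varrho/4$. The terms with derivatives of the cutoff in
$\psi_j$ are therefore $\cO(\rho^{-\infty})$, and we omit the cutoff. On its support
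$\mu q_j=w^{-4}|y|^2$.

Write $\psi_j=e^{iks}v$. From
$\Delta=h^{-1}\pa_sh^{-1}\pa_s+\Delta_y-\kappa h^{-1}\pa_{y_1}$ we obtain
$(H_j-k^2)\psi_j=e^{iks}(P+Q)v$, where
\begin{align*}
 P&=-2ik\pa_s-\Delta_y+w^{-4}|y|^2+2k^2\kappa y_1,\\
 Q&=k^2(h^{-2}-1-2\kappa y_1)-2ik(h^{-2}-1)\pa_s-h^{-2}\pa_s^2
   +h^{-3}h'(ik+\pa_s)+\kappa h^{-1}\pa_{y_1}+\cM .
\end{align*}
Here $\cM=0$ in the scalar case, and
$\cM=kq_j(h^{-1}-1)-ih^{-1}(q_j\pa_s+\frac12q_j')+\frac14q_j^2$ in the magnetic case.
\smallskip

\noindent{\it Step ii)} For $g=g_w(y-\xi)$, direct differentiation gives
\begin{gather*}
 \pa_sg+\nabla_y\gamma\cdot\nabla_yg+\tfrac12(\Delta_y\gamma)g=0,\\
 \big[-\Delta_y+w^{-4}|y|^2+2k^2\kappa y_1\big]g=\big(mw^{-2}-w^{-4}|\xi|^2\big)g .
\end{gather*}
By the choice of $\Phi$ and by \eqref{wb}, \eqref{xi},
\[
 Pv=k^2\big(2\pa_s\gamma+|\nabla_y\gamma|^2\big)v=\cO^*(w^2\rho^{-2})\,v .
\]

\noindent{\it Step iii)} In the tube $h-1=\cO^*(w/\rho)$, $h'=\cO^*(w/\rho^2)$ and $q_j=\cO^*(w^{-2})$.
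Since $w^2\le C\rho$, we also have $\pa_s^iv=\cO^*(w^{-2i})v$ for $i=1,2$, and
$\nabla_yv=\cO^*(w^{-1})v$. Consequently
\[
 Qv=\cO^*\big(w^2\rho^{-2}+(w\rho)^{-1}+w^{-4}\big)\,v .
\]
By \eqref{wb} the three terms are bounded by multiples of $\rho^{-1-2\eta}$, $\rho^{-1-b}$ and $\rho^{-4b}$.
Both $1+b$ and $4b$ exceed $1+2\eta$. Finally, $\gamma=\cO^*(w^2/\rho)$, so that
$ge^{ik\gamma}=\cO^*(w^{-m/2})$, including the derivative in $k$.
\end{proof}

By symmetry, the function
\[
 \Theta_R(k)=\Phi(k,s)+\Phi(k,L-s)
\]
does not depend on $s$. The difference $\Theta_R-kL$ and its first two derivatives are
$\cO(R^{1-2a+C_0\ve}+T^{1-2b})$. This proves assertion ii) of Theorem \ref{mirror}.

On the straight parts $\xi=0$, and $w'$ changes sign under $s\mapsto L-s$. Denote by $\psi_j^{\rm out}$ the
restriction of $\psi_j$ to the initial part $s\le T$ of the tube. Then
\begin{equation}\label{sym}
 \psi_j=\psi_j^{\rm out}+e^{i\Theta_R}\,\cT\psi_j^{\rm out}\qquad\text{for }|x|\le T/2 .
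\end{equation}

\subsection{Size of the potential}

Put $\zeta_1=\zeta((r-R)/\ell)$ and $\zeta_2=\zeta((r-2R)/\ell)$, and define
\[
 W_R=(1-\zeta_2)W_{\rm lat}+\zeta_2\sum W_j .
\]
The sum is taken over distinct curves. In the scalar case this is unambiguous, because $q_j$ does not
depend on the orientation of the curve, and $W_R\ge0$. In both cases $W_R$ is even in the ball
$|x|\le T/2$.

The lattice potential has size $R^{-2a+2\ve}$ and varies on the scale $\ell$. The potential $W_j$ has size
$w_0^{-2}\rho^{2\ve}$ and varies on the scale $\varrho$. Tubes overlap only for $|x|\ge T/2$, with
multiplicity at most $T^\ve$. Therefore
\[
 |\pa^\alpha W_R(x)|\le C_\alpha|x|^{-b(2+|\alpha|)+3\ve},\qquad W_R(x)=0\ \text{ for }|x|\le R .
\]
Since $\eta(2+n)=1/(4n)$, the suprema in $\|W_R\|_{(j)}$ tend to zero for $j\le n$.

Next, let $1+1/n\le p\le2$, and consider $\int|W_R|^p|x|^{-m}dx$. The lattice contributes
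$\cO(R^{1-2ap+C_0\ve})$. The region $|x|\ge T/2$ contributes
$\cO(T^{1-(1-b)m-2bp+C_0\ve})=\cO(T^{-b+C_0\ve})$. In the remaining parts of the tubes we use
$w_0/\rho\le2R^{a-1}$ and $N\le CR^{(1-a)m}$. Their contribution is at most
\[
 CN\int_R^\infty\Big(\frac{w_0}\rho\Big)^mw_0^{-2p}\rho^{C_0\ve}\,d\rho
 \le CR^{1-a}\int_R^\infty w_0^{1-2p}\rho^{C_0\ve-1}\,d\rho\le CR^{1-2ap+C_0\ve}.
\]
In the last step we used $w_0\ge R^a$ for $\rho\le R^{a/b}$, and $w_0\ge\rho^b$ for larger $\rho$. As
$2a(1+1/n)>1$, all the contributions tend to zero. This proves assertion i) of Theorem \ref{mirror}.

\subsection{Gluing the waves}

Put $c_j=(2\pi\ell/R)^{m/2}\chi(\theta_j)Y(\theta_j)$. These numbers are real, and $\sum c_j^2\le C$. Let
$\psi^{\rm out}=\sum c_j\psi_j^{\rm out}$. We first check that this wave matches the lattice wave.

\begin{lemma}\label{match}
Let $\Phi_1=\Phi_0(k,2R)+k(r-2R)$. In the shell $2R\le r\le2R+\ell$ we have
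$\psi^{\rm out}-\psi^+=r^{-m/2}e^{i\Phi_1}Z$, where
\[
 \|Z(k,r,\cdot)\|_{L^2(\Sp)}=o(1),\qquad Z=\cO^*(1),\qquad \pa_rZ=\cO^*(R^{-a}).
\]
\end{lemma}

\begin{proof}
In this shell $\tau=\mu\Lambda$ is independent of $r$, so
$\psi^+=r^{-m/2}e^{i\Phi_0}\chi Y\phi_\tau$, and $\Phi_0-\Phi_1=\cO^*(R^{-a})$. In the $j$-th tube
\[
 s-r=\cO^*(R^{-2\eta}),\qquad \gamma=\cO^*(R^{-2\eta}),\qquad
 \Phi(k,s)-\Phi_1(k,s)=\cO^*(R^{-a}).
\]
So the phases of both waves are $\Phi_1+o(1)$. The last two bounds for $Z$ follow from the explicit
formulas, separately for each wave.

It remains to compare the amplitudes on a lattice cell $z-z_0\in[-\pi,\pi]^m$, where
$z_0\in2\pi\mathbb Z^m$. The function $\chi Y$ varies by $\cO^*(R^{a-3/4})=o(1)$ on the cell. This settles the
cells whose center is not one of the $\theta_j$. On the cell with center $\theta_j$ we have
$|y|=\ell_r|z-z_0|(1+\cO(R^{-1/2}))$. By the choice of $\Lambda$ in \eqref{width},
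\[
 \ell_r(2/\tau)^{1/4}=w(1+o(1)).
\]
Hence \eqref{harm} shows that $r^{-m/2}\phi_\tau(z)$ equals $(2\pi\ell/R)^{m/2}g_w(y)$ up to a relative
error $o(1)$ in $L^2$ of the cell. The cutoff in $\psi_j$ also produces a relative error $o(1)$. These
errors are uniform in $j$, and the cells are disjoint. Summing the squares, we obtain the first bound.
\end{proof}

\noindent{\bf Proof of \eqref{echo}.} Write $\Theta=\Theta_R$ and define
\[
 \Psi=\vp(k)\Big[\chi_0(1-\zeta_1)(u^++e^{i\Theta}u^-)
 +\zeta_1(1-\zeta_2)(\psi^++e^{i\Theta}\cT\psi^+)+\zeta_2\sum_{j=1}^Nc_j\psi_j\Big].
\]
This function is smooth and has compact support in $(k,x)$. For large $R$,
\[
 (H_R-k^2)\Psi=F^++e^{i\Theta}F^-+\vp\,\cE,
\]
where $\cE$ vanishes for $|x|\le R$. By Lemma \ref{lD} i) and ii), it suffices to prove that
$\cD_{H_R}(\vp\cE)\to0$.

We split $\cE$ into pieces by sharp cutoffs in $x$ and apply Lemma \ref{rule} to each piece. For
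$R\le r\le T/2$, relation \eqref{sym} and the evenness of $W_R$ give
$\cE=\cE^++e^{i\Theta}\cT\cE^+$, where $\cE^+$ is produced by $u^+$, $\psi^+$ and $\psi^{\rm out}$. The
hypotheses of Lemma \ref{rule} are preserved by $\cT$ and by multiplication by $e^{i\Theta}$. So in this
region it is enough to consider $\cE^+$.
\smallskip

\noindent{\it Step i)} For $R\le r\le2R$,
\[
 \cE^+=\zeta_1(H_{\rm lat}-k^2)\psi^++[-\Delta,\zeta_1](\psi^+-u^+).
\]
By Lemmas \ref{lat} and \ref{rule} with $l=R$, the first term contributes $\cO(R^{-2\eta+C_0\ve})$. The
second is supported in $R\le r\le R+\ell$, where $\lambda=0$. There, by \eqref{hankel},
\[
 \psi^+-u^+=r^{-m/2}e^{ikr}Y(\theta)\big(\chi(\theta)-1-c(kr)\big).
\]
Since $\|\chi-1\|_{L^2(\Sp)}=o(1)$, the commutator has the form $e^{ikr}f$ with
$\|f\|_\perp+\|\pa_kf\|_\perp=o(1)/\ell$. Its contribution is $o(1)$, by Lemma \ref{rule} with $l=\ell$.
\smallskip

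\noindent{\it Step ii)} In the shell $2R\le r\le2R+\ell$ all the potentials and their first derivatives are
$\cO^*(R^{-2a})$. Hence Lemmas \ref{lat} and \ref{guide} give
\[
 \cE^+=[-\Delta,\zeta_2](\psi^{\rm out}-\psi^+)+r^{-m/2}e^{i\Phi_1}\cO^*(R^{-2a}).
\]
By Lemma \ref{match}, $\cE^+=e^{i\Phi_1}f$ with $\|f\|_\perp=o(1)/\ell$ and
$\|\pa_kf\|_\perp\le CR^{C_0\ve}/\ell=o(1)$. The contribution is again $o(1)$.
\smallskip

\noindent{\it Step iii)} For $2R+\ell\le r\le T/2$ we have
$\cE^+=\sum c_j(H_j-k^2)\psi_j^{\rm out}$. The terms have disjoint supports and the same phase function
$\Phi(k,s)$. On a dyadic interval $l\le s\le2l$ we can therefore apply Lemma \ref{rule} to the whole sum,
taking the union of the normal discs as the cross section. By Lemma \ref{guide} and
$\sum c_j^2\le C$, this interval contributes $\cO(l^{-2\eta+C_0\ve})$. The sum over dyadic $l\ge R$ is
$\cO(R^{-\eta})$.
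\smallskip

\noindent{\it Step iv)} For $r\ge T/2$,
\[
 \cE=\sum_{j=1}^Nc_j\big[(H_j-k^2)\psi_j+(H_R-H_j)\psi_j\big],\qquad N\le T^\ve,
\]
and we estimate each term separately. By Lemma \ref{guide}, $(H_j-k^2)\psi_j$ contributes
$\cO(T^{-2\eta+C_0\ve})$. The term $(H_R-H_j)\psi_j$ is of the form $w^{-m/2}e^{i\Phi}\cO^*(T^{-2b})$. It is
supported at the crossings, that is, on at most $T^\ve$ intervals of $s$ of length $T^{b+2\ve}$. By Lemma
\ref{rule} it contributes $\cO(T^{-b+C_0\ve})$. The sum over $j$ tends to zero.
\smallskip

Thus $\cD_{H_R}(\vp\cE)\to0$, which proves \eqref{echo} and Theorem \ref{mirror}. \qed

\end{document}
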